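\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\Sph{\mathbb S}
\def\HH{\mathcal H}
\def\cA{\mathcal A}
\def\FF{\mathcal F}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\SO{\mathrm{SO}}
\def\lie{\mathfrak{g}}
\def\eps{\varepsilon}
\def\Ad{\mathrm{Ad}}
\def\Dil{\mathsf{D}}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\ip#1#2{\langle #1,#2\rangle}
\def\bea{\begin{eqnarray}} \def\eea{\end{eqnarray}}

\begin{document}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\title{\bf The Central Charge Bounds the Number of Fields \\
in Unitary Conformal Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a unitary conformal quantum field theory in $D\geq3$ space-time
dimensions, the number of independent fields of scaling dimension at most
$d$ is shown not to exceed $C\,c^{\,4d/(D-2)+\eps}$. Here $c$ is the
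normalization of the two-point function of the stress-energy tensor, and
$C$ depends on $D$, $d$ and $\eps>0$ but not on the theory. Free fields
attain one half of this exponent. Discreteness of the spectrum is part of
the conclusion, and no internal symmetry or expansion in $1/c$ is used. We
also prove that $c$ has a universal positive lower bound, and that operator
product coefficients are bounded in terms of the scaling dimensions alone.
The spectra and operator product coefficients of all theories with bounded
central charge therefore form a precompact set. The upper bounds have no
counterpart in two dimensions.
\end{abstract}

\vskip5mm

PACS: 11.10.Cd, 11.25.Hf

MSC 2020: 81T05, 81T40, 46L60, 22E70

\newpage

\section{Introduction}
\label{sec1}\setcounter{equation}{0}

Conformal invariance fixes the two-point function of the stress-energy
tensor up to a factor, the {\em central charge} $c$. We normalize it to
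$c=1$ for a real massless free scalar field, whose dimension is
$d_0:=(D-2)/2$. It is customary to regard $c$ as a measure of the number of
degrees of freedom. A more literal measure is the number $n(d)$ of
independent states of conformal energy at most $d$, that is, of local
fields of dimension at most $d$. For $N$ free scalar fields one has $c=N$,
and counting Wick monomials gives
\bea \label{free}
n(kd_0)\;\geq\;\frac{c^k}{k!}\,,\qquad k=1,2,\ldots\;.
\eea

For one class of theories, unitarity is known to tie the two measures
together. The operator product expansion (OPE) of a globally conformal
invariant scalar field of dimension $2d_0$ gives rise to a bilocal field,
whose modes span an infinite-dimensional Lie algebra with a central
parameter $N$. This parameter is also the central charge of the
stress-energy tensor contained in the bilocal field. Nikolov, Stanev and
Todorov \cite{NST02} showed that positivity forces $N$ to be an integer.
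Bakalov, Nikolov, Rehren and Todorov \cite{BNRT07} classified the unitary
positive-energy representations, and found them all in the Fock space of
$N$ free fields. In this class, then, the central charge cannot be small,
the normalized OPE coefficients cannot be large, and the multiplicities at
a given energy grow at most like a power of the central charge. The proofs
depend on the Lie algebra structure, and the theories that possess it are
built from free fields \cite{NRT08}.

We shall show that all three conclusions hold in {\em every} unitary
conformal theory with a stress-energy tensor in $D\geq3$ dimensions,
interacting or not. The main result is the bound
\bea \label{main}
n(d)\;\leq\;C(D,d,\eps)\;c^{\,2d/d_0+\eps}\qquad(\eps>0),
\eea
which should be compared with (\ref{free}). We work with local algebras of
bounded operators and assume no phase space condition of the Haag--Swieca
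type \cite{HS65}. Thus even the finiteness of $n(d)$, which is usually
postulated, is deduced.

Statements of this kind have been sought from several sides. The numerical
conformal bootstrap gives upper bounds on OPE coefficients \cite{CR10} and
lower bounds on $c$ \cite{PS11,RRV11} in the presence of a scalar field of
low dimension. If that field is a multiplet of an internal symmetry and
its dimension is close to $d_0$, the lower bound on $c$ grows with the size
of the multiplet \cite{PSV12,KPS14}. Numerical bounds from the four-point
function of the stress-energy tensor in $D=3$ were obtained in
\cite{DKKPS18}. For theories with a gravitational dual, a bound on $n(d)$
by a power of $c$ is a form of the conjectured {\em species bound}
\cite{Dv10}, which has been derived from dispersion relations within weakly
coupled gravity \cite{CL24}. Finally, it has been asked whether spaces of
conformal theories with bounded central charge are compact
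\cite{KS01,Do13}. We know of no earlier proof, for general theories in
$D\geq3$ and arbitrary $d$, that $n(d)$ is bounded by any function of $c$
and $d$.

The restriction to $D\geq3$ is necessary. A free boson in two dimensions
with values in a circle of radius $R$ has a fixed central charge, while
$n(1)$ grows without bound as $R\to\infty$. Normalized sums of its light
vertex operators also have arbitrarily large three-point functions. For
this reason the bounds of Hellerman and Schmidt-Colinet \cite{HSC11} and
the compactness conjecture of Kontsevich and Soibelman \cite{KS01}, both in
two dimensions, assume a gap in the spectrum.

Our argument rests on an elementary consequence of energy positivity: a
state of bounded energy cannot give a sizable time derivative to many
mutually commuting observables. We apply it twice. First, with observables
in small double cones, it shows that every state of bounded energy is close
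to the vacuum at short distances, at a rate independent of the theory. Each
field can therefore be approximated very accurately by bounded local
operators of controlled norm (Sect.~\ref{sec2}). Next, we take such
operators $a_1,\ldots,a_N$ for $N$ orthonormal fields, place them in a
double cone of size $\ell$ and their mirror images $\bar a_i$ near
infinity, and consider the squared norm $Z(\ell)$ of the vector
$N^{-1}\sum_ia_i\bar a_i\Omega$. It is at least of order $\ell^{4d}$, while
its limit as $\ell\to0$ is of order $1/N$. If $N$ is large, $Z$ must
therefore keep varying down to very small $\ell$. By the Ward identity, any
such variation produces a signal of size $c^{-1/2}$ in a normalized
component of the stress-energy tensor between the two regions. By Lorentz
invariance it does so in about $\ell^{-(D-2)}$ mutually spacelike places,
and this is incompatible with the available energy once $\ell^{-(D-2)}$ is
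much larger than $c$ (Sect.~\ref{sec3}).

Several ingredients have precedents. Energy bounds for sums of spacelike
separated operators appear in Buchholz's harmonic analysis of local
operators \cite{B90}, and the conflict between a conserved flux and Lorentz
invariance recalls his argument on Gauss' law \cite{B86}. The passage from
bounded operators to point fields by dilations is that of Fredenhagen and
J\"or\ss\ \cite{FJ96}, and the relation between the modular operator and
the conformal Hamiltonian is taken from \cite{BDL07}. Mirror symmetric
configurations probed by the stress-energy tensor were used in \cite{HKT17},
and our study of $Z(\ell)$ was suggested by the light-cone bootstrap
\cite{FKPS13,KZ13}.

\section{Universal bounds: general conformal nets}
\label{sec2}\setcounter{equation}{0}

After stating all results, we prove in this section those that need no
stress-energy tensor.

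\subsection{Statement of the results}

Let $D\geq3$, and let $G$ be the universal covering of the connected
conformal group, with Lie algebra $\lie=\mathfrak{so}(D,2)$. It acts on the
cylinder $\RR\times\Sph^{D-1}$, which contains Minkowski space. By a double
cone we mean any $G$-transform of one of the regions
\bea
O_r=\{x:\ |x^0|+|\vec x|<r\}.
\eea
The spacelike complement $O'$ of a double cone in the cylinder is again a
double cone.

A {\em conformal net} assigns to each double cone a von Neumann algebra
$\cA(O)$ on a Hilbert space $\HH$. The assignment preserves inclusions,
spacelike separated algebras commute, and there is a continuous unitary
representation $U$ of $G$ such that $\alpha_g=\Ad\,U(g)$ maps $\cA(O)$ onto
$\cA(gO)$. The conformal Hamiltonian $H$ is positive, and there is an
invariant unit vector $\Omega$, unique up to a phase and cyclic for the
net. Conformally covariant nets on Minkowski space extend to the cylinder
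in this form \cite{BGL93}. We write $\omega$ for the vacuum state and
$\Pi_E$ for the spectral projection of $H$ belonging to $[0,E]$, and put
\bea
n(d)=\dim\Pi_d\HH .
\eea
Inner products are linear in the second argument. The closure of
$\{a\Omega:a=a^*\in\cA(O)\}$ is denoted by $\cR(O)$.

For $X\in\lie$ let $\delta_X$ be the derivation generating $\alpha_{\exp
sX}$. If $g\mapsto\alpha_g(a)$ is $k$ times continuously differentiable in
norm, we denote by $\|a\|_k$ the sum of the norms of $a$ and of its
derivatives of order at most $k$ along a fixed basis of $\lie$. Otherwise
$\|a\|_k=\infty$. The generator of the translations along $x$ is
$P_x\in\lie$, and $P$ is the generator of time translations.

A {\em stress-energy tensor} is a nonzero hermitian Wightman field
$T_{\mu\nu}$ on $\HH$ which is symmetric, traceless, conserved and
conformally covariant of dimension $D$, and which has the following two
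properties.
\begin{itemize}
\item[(T1)] $T_{\mu\nu}(f)\Omega\in\cR(O)$ for real $f$ with support in $O$.
\item[(T2)] Let $O\subset\tilde O$, and let $Q=T_{00}(f)$, where $f$ is real,
is supported in $\tilde O$, and agrees on a neighborhood of the points not
spacelike to $O$ with a function of $x^0$ alone of integral one. Then for
all $a\in\cA(O)$ with $\|a\|_1<\infty$ and all $b\in\cA(\tilde O')$,
\bea \label{ward}
\omega(\delta_P(a)\,b)=i\ip{Q\Omega}{ab\,\Omega}
-i\ip{(ab)^*\Omega}{Q\Omega}.
\eea
\end{itemize}
The central charge $c>0$ is the ratio of the two-point function of
$T_{\mu\nu}$ to that of the conformal stress-energy tensor of a real free
scalar field.

\medskip
{\bf Remark 1:} Both properties hold if the net is generated by Wightman
fields affiliated with it, among them $T_{\mu\nu}$, and $T_{00}$ generates
the time translations of these fields. For polynomials $a$, $b$ in the
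fields, (\ref{ward}) is the usual Ward identity. It extends to bounded
operators, first in $a$ and then in $b$, because the polynomials applied to
$\Omega$ form a core for the Tomita operator of each double cone.
\medskip

Throughout the paper, $C$ and $\gamma$ denote positive constants (large and
small, respectively) that may change from line to line. They may depend on
$D$ and on the parameters $d$, $E$, $k$, $m$, $n$, $\eps$, but {\em never on
the theory}.

\medskip
\noindent
{\bf Theorem 1.} {\it Consider a conformal net in\/ $D\geq3$ dimensions with
a stress-energy tensor of central charge\/ $c$. Then:

{\rm(i)} $c\geq\gamma$, where\/ $\gamma>0$ depends only on\/ $D$.

{\rm(ii)} For all\/ $d>0$ and\/ $\eps>0$,
\[
n(d)\leq C\,c^{\,2d/d_0+\eps},
\]
where\/ $C$ depends only on\/ $D$, $d$ and\/ $\eps$. In particular, $H$ has
discrete spectrum with finite multiplicities.}
\medskip

The second result concerns the strength of the interaction. In Subsect.\
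\ref{corrsect} we construct, at spacelike separation, the correlation
functions of the point fields $\phi_\xi$ that correspond to vectors $\xi$ of
bounded conformal energy.

\medskip
\noindent
{\bf Theorem 2.} {\it Consider any conformal net in\/ $D\geq3$ dimensions.
If\/ $\xi_1,\ldots,\xi_n\in\Pi_d\HH$ and the double cones\/ $O_1+x_j$ are
mutually spacelike, then
\bea \label{corr}
\bigl|\langle\phi_{\xi_1}(x_1)\cdots\phi_{\xi_n}(x_n)\rangle\bigr|
\leq C\,\|\xi_1\|\cdots\|\xi_n\|,
\eea
where\/ $C$ depends only on\/ $D$, $d$ and\/ $n$.}
\medskip

In the situation of Theorem 1, choose an orthonormal basis $\xi_j$ of
eigenvectors of $H$, with eigenvalues $d_1\leq d_2\leq\cdots$. The OPE
coefficients $f_{ijk}$ are the values of the three-point functions of
$\phi_{\xi_i},\phi_{\xi_j},\phi_{\xi_k}$ at one fixed configuration of the
kind just described.

\medskip
\noindent
{\bf Corollary 1.} {\it Every sequence of such theories, with fixed\/ $D$ and
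bounded central charges, has a subsequence along which all\/ $d_j$ and all\/
$f_{ijk}$ converge to finite limits. The limiting spectrum is discrete, with
finite multiplicities.}
\medskip

Theorem 1 also applies to charged fields. Let $\FF$ be a conformal net of
Bose and Fermi fields with normal commutation relations and with a
stress-energy tensor, and let a compact gauge group act on it. Its Hilbert
space decomposes as $\bigoplus_\pi\HH_\pi\otimes\CC^{\dim\pi}$, where $\pi$
runs over irreducible representations of the group and the $\HH_\pi$ are
superselection sectors of the gauge invariant observables.

\medskip
\noindent
{\bf Corollary 2.} {\it With\/ $C$ depending only on\/ $D$, $d$ and\/ $\eps$,
\bea
\sum\nolimits_\pi\dim\pi\cdot\dim\Pi_d\HH_\pi\leq C\,c^{\,2d/d_0+\eps}.
\eea}

Thus the number of sectors with ground state energy at most $d$, and their
multiplicities, are polynomially bounded in $c$, as they are for the bilocal
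fields of \cite{BNRT07}.

Theorem 2 is proved in Subsect.\ \ref{probesect}--\ref{corrsect}. Theorem 1
and the corollaries are proved in Sect.~\ref{sec3}, apart from one identity
for the stress-energy tensor which is derived in Appendix~\ref{AA}.

\subsection{The modular operator and the conformal Hamiltonian}
\label{modsect}

We collect the standard facts that will be used. Let $V_r$ be the unitary
operator of the dilation $x\mapsto rx$, and $\beta_r=\Ad\,V_r$. Let
$\Dil\in\lie$ be the generator of dilations, so that
$\beta_r=\alpha_{\exp(\log r)\Dil}$. For $r\leq1$ one has
$\|\beta_r(a)\|_k\leq Cr^{-k}\|a\|_k$.

The vacuum is cyclic and separating for every $\cA(O)$. Let $\Delta$ and $J$
be the modular operator and conjugation of $M:=\cA(O_1)$. By \cite{BGL93},
Haag duality $\cA(O)'=\cA(O')$ holds, $\Delta^{is}$ represents a
one-parameter subgroup of $G$, and $J$ implements the conformal inversion
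exchanging $O_r$ and $O_{1/r}'$. The local algebras are continuous under
dilations of the double cone, so derivatives of an element of $\cA(O)$ stay
in $\cA(O)$. For $a\in M$ we put
\bea
\hat a=\Delta^{1/4}a\Omega,\qquad\bar a=JaJ\in M'.
\eea
Then $\|\hat a\|\leq\|a\|$ and $\|\bar a\|_k\leq C\|a\|_k$. For $a,b\in M$
and $r\leq1$,
\bea \label{hat}
\omega(\bar a\,b)=\ip{\hat a}{\hat b},\qquad
\overline{\beta_r(a)}=\beta_{1/r}(\bar a),\qquad
\widehat{\beta_r(a)}=r^H\hat a .
\eea
The last formula is the identity of \cite{BDL07} for positive-energy
representations of $\mathfrak{sl}(2,\RR)$, applied to the subalgebra
containing $P$, $\Dil$ and $H$. It says that $\hat a$ is the state created
by $a$ in radial quantization.

For $\Psi\in\cR(O_1')$ one has $\|\Delta^{-1/4}\Psi\|\leq\|\Psi\|$, and
similarly $\|\Delta^{1/4}\Psi\|\leq\|\Psi\|$ for $\Psi\in\cR(O_1)$. Hence
(\ref{hat}) gives the following cluster estimate. If $\zeta$ is in the
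domain of $\Delta^{1/2}$ and $\Pi_E\Delta^{1/4}\zeta=0$, then
\bea \label{cluster}
|\ip{\Psi}{V_r\zeta}|\leq(r/\rho)^E\,\|\Psi\|\,\|\Delta^{1/4}\zeta\|
\qquad\hbox{for}\quad r\leq\rho,\quad\Psi\in\cR(O_\rho').
\eea

The Lie algebra $\lie$ has a basis of conjugates of $P$, and these are
represented by positive operators. Each generator is bounded by a multiple
of $H$ as a quadratic form, and is a sum of three terms that shift $H$ by
$0$ and $\pm1$. Consequently $\ker H=\CC\Omega$, and for fixed $X\in\lie$
and $\xi\in\Pi_E\HH$,
\bea \label{analytic}
\|dU(X)^j\xi\|\leq C^j(E+1)(E+2)\cdots(E+j)\,\|\xi\|\qquad(j\geq1).
\eea
In particular, $s\mapsto U(\exp sX)\xi$ extends analytically to a strip
$|\im s|\leq\gamma$ and is bounded there by $C\|\xi\|$.

Let $K\subset G$ be the compact subgroup covering the rotation group of
$\Sph^{D-1}$. It commutes with $H$. By (\ref{analytic}), the irreducible
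representations of $K$ that occur in $\Pi_E\HH$ belong to a finite set
independent of the theory, which we take to be closed under conjugation.
There is therefore a real central function $\chi_E$ on $K$, independent of
the theory, such that
\bea \label{types}
\int_K\chi_E(R)\,U(R)\,dR\quad\hbox{is a projection}\ \geq\Pi_E .
\eea
The same applies to the subgroup $K_0\subset K$ covering the spatial
rotations $\SO(D-1)$ of Minkowski space. This subgroup commutes with
$\Delta$, $J$ and $V_r$.

\subsection{Unitarity bounds from commuting observables}
\label{probesect}

\noindent
{\bf Lemma 1.} {\it Let\/ $X\in\lie$ be such that\/ $S=-i\,dU(X)\geq0$. Let\/
$b_1,\ldots,b_L$ be self-adjoint operators localized in mutually spacelike
double cones, with\/ $\|b_l\|_1<\infty$ and\/
$\|b_l\|\,\|\delta_Xb_l\|\leq\kappa$. Then every normal state\/ $\varphi$
on\/ $B(\HH)$ satisfies
\bea \label{probe}
\sum\nolimits_l\varphi(\delta_Xb_l)^2\leq4\kappa\,\varphi(S).
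\eea}

Indeed, let $u=\exp(i\sum_ls_lb_l)$ with real $s_l$. This operator preserves
the domain of $S$, and by locality
\bea
0\leq u^*Su=S+\sum\nolimits_l\int_0^{s_l}e^{-isb_l}\,\delta_X(b_l)\,
e^{isb_l}\,ds .
\eea
The integrand differs from $\delta_Xb_l$ by at most $2\kappa|s|$ in norm.
Hence
\[
0\leq\varphi(S)+\sum\nolimits_l\bigl(s_l\,\varphi(\delta_Xb_l)
+\kappa s_l^2\bigr),
\]
and minimizing over the $s_l$ gives (\ref{probe}).

\medskip
\noindent
{\bf Lemma 2.} {\it Let\/ $\xi\in\Pi_E\HH$ be a unit vector, and let\/
$\varphi$ be the average over\/ $K$ of its vector state. Then
\bea \label{near}
|\varphi(a)-\omega(a)|\leq C\,r^{1/2}\,\|a\|\qquad\hbox{for all}\quad
a\in\cA(O_r),\quad r\leq1 .
\eea}

By (\ref{analytic}), the functional $\varphi'=\varphi\circ\delta_\Dil$
extends to a normal functional on $B(\HH)$, and
$\|\varphi'\circ\alpha_g-\varphi'\|\leq C\,\mathrm{dist}(g,1)$ for $g$ near
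the identity. Let $a=a^*\in\cA(O_r)$ have norm one. Average $\alpha_g(a)$
with a smooth bump function of width $\gamma r$ around the identity of $G$.
The result is a self-adjoint $b\in\cA(O_{2r})$ with
\bea
\|b\|\leq1,\qquad\|b\|_1\leq C/r,\qquad|\varphi'(a)-\varphi'(b)|\leq Cr.
\eea

There are $L\geq\gamma r^{1-D}$ rotations $R_l\in K$ for which the double
cones $R_lO_{2r}$ are mutually spacelike. Put $b_l=\alpha_{R_l}(b)$. Since
$\varphi$ is $K$-invariant,
$\varphi'(b)=\varphi(\delta_{\Ad(R_l)\Dil}\,b_l)$ for every $l$. Expand
$\Ad(R_l)\Dil$ in a basis $X_j$ of $\lie$ represented by positive operators.
The coefficients are bounded, so Lemma 1, applied to each $X_j$ with
$\kappa=C/r$, gives
\bea
L\,\varphi'(b)^2\leq C\sum\nolimits_j\sum\nolimits_l
\varphi(\delta_{X_j}b_l)^2\leq C/r .
\eea
Thus $|\varphi'(a)|\leq C(r^{d_0}+r)\leq Cr^{1/2}$. This is where $D\geq3$
enters.

Now apply this estimate to $\beta_s(a)\in\cA(O_{sr})$ and integrate
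$s\,\partial_s\,\varphi(\beta_s(a))=\varphi'(\beta_s(a))$ over $0<s\leq1$. By
(\ref{hat}) and $\ker H=\CC\Omega$, the operators $\beta_s(a)$ converge to
$\omega(a)$ as $s\to0$ between vectors of $M'\Omega$, and hence weakly. This
yields (\ref{near}).

\subsection{Bounded operators for states of bounded energy}
\label{liftsect}

The following statement is a form of the Reeh--Schlieder theorem with
constants that are uniform over all theories.

\medskip
\noindent
{\bf Proposition 1.} {\it Let\/ $0\leq d\leq E$, $k\geq0$ and\/ $0<r\leq1$.
For every\/ $\xi\in\Pi_d\HH$ there is an\/ $a\in\cA(O_r)$ such that
\bea \label{lift}
\Pi_E\,\hat a=\xi,\qquad\|\hat a-\xi\|\leq C\,r^{E-d}\|\xi\|,\qquad
\|a\|_j\leq C\,r^{-d-j}\|\xi\|\quad(j\leq k).
\eea}

It is enough to treat $r=1$ and $d=E$. For if $a_0\in M$ is the operator
provided by that case for the vector $r^{-H}\xi$, then $a=\beta_r(a_0)$
satisfies (\ref{lift}) by (\ref{hat}). We thus have to show that the map
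$a\mapsto\Pi_E\hat a$, defined on the Banach space $\{a\in
M:\|a\|_k<\infty\}$, is onto $\Pi_E\HH$ with a uniform bound on preimages.
By duality this amounts to a lower bound $\eta\geq\gamma$ for
\bea
\eta:=\sup\bigl\{|\ip{\xi}{\hat a}|:\ a\in M,\ \|a\|_k\leq1\bigr\},
\eea
valid for all unit vectors $\xi\in\Pi_E\HH$.

We first find an operator localized in a large double cone that creates
$\xi$ with a definite amplitude. Let $\omega_\xi$ be the vector state of
$\xi$ and $\varphi$ its average over $K$. By (\ref{types}) and the Schwarz
inequality, $\omega_\xi\leq C_1\varphi$ with a universal $C_1\geq1$. It
follows that $\|\omega_\xi-\varphi\|\leq2-2/C_1$. By Lemma 2 there is a
universal $\rho<1$ such that, in restriction to $\cA(O_\rho)$,
\bea
\|\omega_\xi-\omega\|\leq2-1/C_1 .
\eea
The representative of $\omega_\xi$ in the natural cone of
$(\cA(O_\rho),\Omega)$ has the form $u^*\xi$, with a partial isometry
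$u\in\cA(O_\rho)'$. Araki's inequality
$\|u^*\xi-\Omega\|^2\leq\|\omega_\xi-\omega\|$ \cite{A74} then gives
$\ip{\xi}{u\Omega}\geq1/(2C_1)$.

There is a rotation in $K$ that maps $O_\rho'$ onto $O_{1/\rho}$. Applying
the above to the rotated vector, we may take $u\in\cA(O_{1/\rho})$ instead.
By (\ref{analytic}), averaging $u$ over a small fixed neighborhood of the
identity of $G$ hardly changes $\ip{\xi}{u\Omega}$. We obtain
\bea \label{large}
u\in\cA(O_{2/\rho}),\qquad\|u\|_k\leq C,\qquad
|\ip{\xi}{u\Omega}|\geq\gamma .
\eea

It remains to compare (\ref{large}) with $\eta$, which we do by two analytic
continuations. For $a\in M$, the function
$z\mapsto e^{z^2}\ip{\xi}{\Delta^za\Omega}$ is analytic in a strip
$-\gamma\leq\re z\leq1/4$ and bounded there by $C\|a\|$, by
(\ref{analytic}). On the line $\re z=1/4$ it is bounded by $C\eta\|a\|_k$,
because
\bea \label{modgrowth}
\|\Delta^{is}a\Delta^{-is}\|_k\leq Ce^{C|s|}\|a\|_k .
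\eea
The three lines theorem gives
\bea \label{three}
|\ip{\xi}{a\Omega}|\leq C\,\eta^{\gamma}\,\|a\|_k\qquad(a\in M).
\eea
Next, the function $s\mapsto\ip{\xi}{V_{e^{-s}}u\Omega}$ is analytic and
bounded by $C$ in a strip $|\im s|\leq\gamma$. On the unit interval starting
at $s=\log(2/\rho)$ we have $\beta_{e^{-s}}(u)\in M$, so there the function
is bounded by $C\eta^\gamma$, by (\ref{three}). The harmonic measure of this
interval, seen from $s=0$, is a universal positive number. The two constants
theorem therefore yields $|\ip{\xi}{u\Omega}|\leq C\eta^{\gamma}$ with a
smaller exponent. Together with (\ref{large}) this bounds $\eta$ from below,
and Proposition 1 follows.

\subsection{Correlation functions}
\label{corrsect}

Let $\xi_j$ and $x_j$ be as in Theorem 2. We may assume $d\geq1$ and
$\|\xi_j\|=1$. Proposition 1 with $E=(n+1)d$ provides operators
$a_j^r\in\cA(O_r)$ with
\bea \label{approx}
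\|a_j^r\|\leq Cr^{-d},\qquad\|\hat a_j^r-\xi_j\|\leq Cr^{nd}.
\eea
We define
\bea \label{defcorr}
\langle\phi_{\xi_1}(x_1)\cdots\phi_{\xi_n}(x_n)\rangle
=\lim_{r\to0}\omega\bigl(\alpha_{x_1}(a_1^r)\cdots\alpha_{x_n}(a_n^r)\bigr).
\eea
By (\ref{hat}), $|\omega(ya)|\leq\|y\|\,\|\hat a\|$ for $a\in M$ and $y\in
M'$. The factors in (\ref{defcorr}) commute. Changing them one at a time, we
see that the expectation value changes by at most
$Cr^{nd}r^{-(n-1)d}=Cr^d$ when $r$ is replaced by any $r'\in[r/2,r]$. Hence
the limit exists and differs by at most $C$ from the value at $r=1$. The
same estimate shows that it does not depend on the choice of operators
satisfying (\ref{approx}).

If $\phi_j$ are covariant Wightman fields affiliated with the net and
$\xi_j=\Delta^{1/4}\phi_j(0)\Omega$ are their states in radial quantization,
then (\ref{defcorr}) is their Wightman function. To see this, smear in the
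$x_j$ and replace the fields one at a time by the operators $a_j^r$; each
replacement costs $O(r^d)$ as before.

This proves Theorem 2.

\section{Universal bounds: nets with a stress-energy tensor}
\label{sec3}\setcounter{equation}{0}

From now on the net has a stress-energy tensor with central charge $c$.

\subsection{A bounded observable for the energy flux}
\label{detsect}

Let $x_*=(0,1,0,\ldots,0)$ and $O_*=O_{1/4}+x_*$. This double cone is
spacelike to $O_{1/2}$ and contained in $O_2$. The Ward identity expresses
$\omega(\delta_P(a)b)$ through a commutator. We shall express it, up to a
very small error, through an observable in $O_*$, which commutes with both
$a$ and $b$.

\medskip
\noindent
{\bf Proposition 2.} {\it For every\/ $m\geq1$ and\/ $0<r\leq1/16$ there is a
self-adjoint\/ $Y\in\cA(O_*)$ with\/ $\|Y\|_1\leq C\sqrt c\;r^{-D-1}$ such that
\bea \label{det}
\bigl|\omega(ab\,Y)-\omega(\delta_P(a)\,b)\bigr|
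\leq C\sqrt c\;r^m\,\|a\|\,\|b\|
\eea
for all\/ $a\in\cA(O_r)$ with\/ $\|a\|_1<\infty$ and all\/
$b\in\cA(O_{1/r}')$.}
\medskip

Fix a real, rotation invariant test function $h$ of integral one with
support in $O_1$, and put $\theta_\mu=T_{\mu0}(h)\Omega$. Let $T^r_\mu(x)$ be
the field $T_{\mu0}$ smeared with $r^{-D}h((\,\cdot-x)/r)$, so that
\bea \label{smear}
T^r_\mu(x)\,\Omega=r^{-D}\,U(x)V_r\,\theta_\mu,\qquad
\theta_\mu\in\cR(O_1),\qquad\|\theta_\mu\|\leq C\sqrt c .
\eea
We may assume that $a$ and $b$ are self-adjoint of norm one. We show in
Appendix~\ref{AA} that there are real test functions $f^\mu$, supported in
$O_{1/8}+x_*$ and depending only on $D$ and $m$, such that
\bea \label{flux}
\Bigl|\int f^\mu(x)\,\ip{ab\,\Omega}{T^r_\mu(x)\Omega}\,d^Dx
-\omega(\delta_P(a)\,b)\Bigr|\leq C\sqrt c\;r^m .
\eea

To pass to a bounded operator, let $E=m+D$ and use Proposition 1 to choose
$t_\mu\in M$ with $\Pi_E\hat t_\mu=\Pi_E\Delta^{1/4}\theta_\mu$ and
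$\|t_\mu\|_1\leq C\sqrt c$. For $x\in O_{1/8}+x_*$ the vector
$U(x)^*ab\,\Omega$ lies in $\cR(O_{1/8}')$. Hence (\ref{cluster}) with
$\zeta=t_\mu\Omega-\theta_\mu$ gives
\bea
\bigl|r^{-D}\,\omega\bigl(ab\;\alpha_x\beta_r(t_\mu)\bigr)
-\ip{ab\,\Omega}{T^r_\mu(x)\Omega}\bigr|\leq C\sqrt c\;r^m .
\eea
The second term is real by locality, so the estimate persists when $t_\mu$ is
replaced by its self-adjoint part. After this replacement,
\bea
Y=r^{-D}\int f^\mu(x)\,\alpha_x\beta_r(t_\mu)\,d^Dx
\eea
has all the properties stated in Proposition 2.

We need the analogous statement for dilations, and we need the observable to
be a derivative with respect to a positive generator, so that Lemma 1
applies. Both are achieved by one commutator. Let $X_w\in\lie$ generate the
special conformal transformations in the direction $w$, with the sign chosen
so that $-i\,dU(X_w)\geq0$ for $w$ in the closed forward cone. Put
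\bea
v=(1,1,0,\ldots,0),\qquad\bar v=(1,-1,0,\ldots,0),\qquad X=X_v .
\eea
The invariance of $\omega$ gives
\bea
\omega(ab\,\delta_XY)&=&-\,\omega(\delta_X(a)\,b\,Y)
-\omega(a\,\delta_X(b)\,Y),\nonumber\\
\omega(\delta_{[X,P]}(a)\,b)&=&-\,\omega(\delta_P\delta_X(a)\,b)
-\omega(\delta_P(a)\,\delta_X(b)).\nonumber
\eea
So for twice differentiable $a$ and $b$, localized as in Proposition 2,
\bea \label{det2}
\bigl|\omega(ab\,\delta_XY)-\omega(\delta_{[X,P]}(a)\,b)\bigr|
\leq C\sqrt c\;r^m\,\|a\|_1\|b\|_1 .
\eea
A spatial rotation by $\pi$ gives the same with $\bar v$ in place of $v$ and
a rotated $Y$. Moreover,
\bea \label{dil}
[X_v,P]+[X_{\bar v},P]\quad\hbox{is a nonzero multiple of}\ \Dil .
\eea

As a first application take $m=1$ and $r=1/16$. Then (\ref{det2}) and
(\ref{dil}) imply
\[
|\omega(\delta_\Dil(a)\,b)|\leq C\sqrt c\;\|a\|_1\|b\|_1 .
\]
The representation of $G$ generated by the stress-energy tensor contains a
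unit vector $\xi$ with $H\xi=D\xi$. By Proposition 1 there is an
$a\in\cA(O_r)$ with $\Pi_D\hat a=\xi$ and $\|a\|_2\leq C$. With $b=\bar a$ we
obtain from (\ref{hat})
\bea
D\leq\ip{\hat a}{H\hat a}=\omega(\delta_\Dil(a)\,\bar a)\leq C\sqrt c .
\eea
This proves part (i) of Theorem 1.

\subsection{Lorentz transforms of the flux observable}
\label{boostsect}

Given $a_1,\ldots,a_N\in M$ and $0<\ell\leq1$, we put
\bea
W_\ell=\frac1N\sum_{i=1}^N\beta_\ell(a_i)\,\overline{\beta_\ell(a_i)},
\qquad Z(\ell)=\|W_\ell\Omega\|^2 .
\eea
With $A_{ij}=\beta_\ell(a_i^*a_j)$ we have
$W_\ell^*W_\ell=N^{-2}\sum_{ij}A_{ij}\bar A_{ij}$. Hence, by (\ref{hat}),
\bea \label{Z}
Z(\ell)=\frac1{N^2}\sum\nolimits_{ij}
\bigl\|\ell^H\widehat{a_i^*a_j}\bigr\|^2,\qquad
Z(0):=\lim_{\ell\to0}Z(\ell)=\frac1{N^2}\sum\nolimits_{ij}
|\omega(a_i^*a_j)|^2 .
\eea
If $\|\Pi_d\hat a_i\|\geq1/2$ for all $i$, the component of $W_\ell\Omega$
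along the vacuum gives the lower bound
\bea \label{lower}
Z(\ell)\geq\omega(W_\ell)^2
=\Bigl(\frac1N\sum\nolimits_i\|\ell^H\hat a_i\|^2\Bigr)^2
\geq\frac{\ell^{4d}}{16}\,.
\eea
The central estimate of this paper is the following. Its constants are
independent of $N$.

\medskip
\noindent
{\bf Proposition 3.} {\it Given\/ $d>0$ and\/ $0<\eps<d_0$, there are\/ $k$,
$C$ and\/ $\ell_0>0$, depending only on\/ $D$, $d$ and\/ $\eps$, with the
following property. If\/ $\ell\leq\ell_0$, and if\/
$\|\Pi_d\hat a_i\|\geq1/2$ and\/ $\|a_i\|_k\leq1/\ell$ for all\/ $i$, then
\bea \label{slope}
|\ell\,Z'(\ell)|\leq C\sqrt c\;\ell^{\,d_0-\eps}\,Z(\ell).
\eea}

Put $\sigma=\eps/(D+d_0+2)$ and $r=\ell^\sigma$, and choose integers
\bea \label{km}
k\geq(2d+2)/\sigma,\qquad m\geq(4d+d_0+10)/\sigma .
\eea
Let $Y$ be the operator of Proposition 2 for these $m$ and $r$. Let $\varphi$
be the state defined by the vector $W_\ell\Omega$, and
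$S=-i\,dU(X)\geq0$.

We begin with the energy of $\varphi$. Since $\|W_\ell\|_k\leq
C\ell^{-k-2}$, H\"older's inequality and (\ref{lower}) give
\bea \label{energy}
\varphi(S)\leq
\Bigl(\frac{\|S^kW_\ell\Omega\|}{\|W_\ell\Omega\|}\Bigr)^{1/k}
\leq C\,\ell^{-1-(2d+2)/k}\leq\frac C{\ell\,r}\,.
\eea

Next we produce many commuting copies of $Y$. Identify the orthogonal
complement of $v$ and $\bar v$ with Euclidean $\RR^{D-2}$. For $p\in\RR^{D-2}$
let $\nu_p$ be the null rotation
\bea
v\mapsto v,\qquad y\mapsto y+(p,y)\,v\quad(y\in\RR^{D-2}),\qquad
\bar v\mapsto\bar v+2p+|p|^2v .
\eea
These form an abelian group. With signature $(+,-,\ldots,-)$, for $x,x'\in
O_*$,
\bea
(x-\nu_px')^2=-|p|^2\,(v\cdot x)(v\cdot x')+O(1+|p|),
\eea
and $v\cdot x\leq-3/4$ on $O_*$. Hence the double cones $\nu_pO_*$ are
mutually spacelike when $p$ runs over a lattice $C_2\ZZ^{D-2}$ of large
enough spacing. For $\lambda\geq1$ let $\Lambda$ be the boost with $\Lambda
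v=v/\lambda$ and $\Lambda\bar v=\lambda\bar v$. We use the Lorentz
transformations
\bea
g_p=\Lambda\nu_p,\qquad p\in C_2\ZZ^{D-2},\quad|p|\leq\lambda .
\eea
Their number is $L\geq\gamma\lambda^{D-2}$, and the double cones $g_pO_*$ are
mutually spacelike. The matrices $g_p$ and $g_p^{-1}$ have norm at most
$C\lambda$. So there is a constant $C_3$ such that, with the choice
\bea \label{lambda}
\lambda=\frac r{C_3\,\ell}\,,
\eea
we have $g_p^{-1}O_\ell\subset O_r$ and $g_p^{-1}O_{1/\ell}\supset O_{1/r}$.
We take $\ell_0$ so small that $r\leq1/16$ and $1\leq\lambda\leq1/\ell$.

Put $Y_p=\alpha_{g_p}(Y)$. Since $\Ad(g_p)X=X/\lambda$,
\bea \label{Yp}
\delta_XY_p=\lambda\,\alpha_{g_p}(\delta_XY).
\eea
Lemma 1 with $\kappa=\lambda\|Y\|_1^2$, the Schwarz inequality and
(\ref{energy}) therefore give
\bea \label{small}
\Bigl|\frac1{L\lambda}\sum\nolimits_p\varphi(\delta_XY_p)\Bigr|
\leq2\,\|Y\|_1\Bigl(\frac{\varphi(S)}{L\lambda}\Bigr)^{1/2}
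\leq C\sqrt c\;\ell^{\,d_0}\,r^{-D-d_0-2}
=C\sqrt c\;\ell^{\,d_0-\eps}.
\eea

On the other hand, the left-hand side can be evaluated by means of
(\ref{det2}). Because $P=(P_v+P_{\bar v})/2$ and $[X_v,P_v]=0$,
\bea
\Ad(g_p)[X,P]=[X,P]+\lambda^{-1}[X,P_p].
\eea
The last term is odd in $p$ and drops out of the sum. Apply (\ref{det2}) to
$a=\alpha_{g_p}^{-1}(A_{ij})$ and $b=\alpha_{g_p}^{-1}(\bar A_{ij})$. These
operators have the required localization by (\ref{lambda}), and
$\|a\|_1,\|b\|_1\leq C\lambda^2\ell^{-3}\leq C\ell^{-5}$. Averaging over $i$,
$j$ and $p$, and using (\ref{Yp}), we find
\bea \label{evaluate}
\Bigl|\frac{Z(\ell)}{L\lambda}\sum\nolimits_p\varphi(\delta_XY_p)
-\frac1{N^2}\sum\nolimits_{ij}
\omega\bigl(\delta_{[X,P]}(A_{ij})\,\bar A_{ij}\bigr)\Bigr|
\leq C\sqrt c\;r^m\ell^{-10}.
\eea
By (\ref{km}) and (\ref{lower}), the right-hand side is at most $C\sqrt
c\,\ell^{\,d_0}Z(\ell)$. Combining (\ref{evaluate}) with (\ref{small}), we
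arrive at
\bea
\Bigl|\frac1{N^2}\sum\nolimits_{ij}
\omega\bigl(\delta_{[X_v,P]}(A_{ij})\,\bar A_{ij}\bigr)\Bigr|
\leq C\sqrt c\;\ell^{\,d_0-\eps}\,Z(\ell).
\eea
The rotated argument gives the same bound for $\bar v$. By (\ref{dil}) it then
holds with $\Dil$ in place of $[X_v,P]$. But (\ref{hat}) and (\ref{Z}) show
that
\bea
\ell\,Z'(\ell)=\frac2{N^2}\sum\nolimits_{ij}
\omega\bigl(\delta_\Dil(A_{ij})\,\bar A_{ij}\bigr),
\eea
and Proposition 3 follows.

\subsection{The number of states}
\label{countsect}

Fix $d$ and $\eps$, and let $k$ be as in Proposition 3. Let
$\xi_1,\ldots,\xi_N$ be any finite orthonormal system in $\Pi_d\HH$. We put
\bea \label{ell}
\ell=\ell_1\,(1+c)^{-1/(2d_0-2\eps)},
\eea
where $\ell_1\leq\ell_0$ is a small constant to be fixed below, independent of
$N$ and of the theory. The constants $C$ in this subsection do not depend on
$\ell_1$.

Apply Proposition 1 with $r=\ell^{1/(d+k+1)}$ and $E=d+(2d+1)(d+k+1)$. It
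yields operators $b_i\in M$ with
\bea \label{bi}
\|b_i\|_k\leq Cr/\ell,\qquad\|\hat b_i-\xi_i\|\leq C\ell^{2d+1}.
\eea
In order to control $Z(0)$ we need the inner products of the vectors
$a_i\Omega$ rather than those of the $\hat a_i$. We therefore smear with the
modular group:
\bea
a_i=\int g(s)\,\Delta^{is}b_i\Delta^{-is}\,ds,\qquad
\Theta=\int g(s)\,\Delta^{is}\,ds .
\eea
Here $g$ is a centered Gaussian probability density. By (\ref{analytic}) its
width can be chosen, independently of the theory, so that
$\|(\Theta-1)\Pi_d\|\leq1/4$. Then $\hat a_i=\Theta\hat b_i$, and
$\|a_i\|_k\leq C\|b_i\|_k$ by (\ref{modgrowth}). If $\ell_1$ is small enough,
we conclude from (\ref{bi}) that
\bea
\|\Pi_d\hat a_i\|\geq1/2,\qquad\|a_i\|_k\leq1/\ell .
\eea
The hypotheses of Proposition 3 thus hold on the whole interval $(0,\ell]$.
Integrating (\ref{slope}) and using (\ref{ell}), we obtain
\bea \label{ratio}
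Z(\ell)\leq Z(0)\,\exp\bigl(C\sqrt c\;\ell^{\,d_0-\eps}\bigr)\leq C\,Z(0).
\eea

Since $\Theta$ is a Gaussian function of $\log\Delta$, the operator
$B=\Delta^{-1/4}\Theta$ is bounded, with $\|B\|\leq C$, and $a_i\Omega=B\hat
b_i$. Therefore $\omega(a_i^*a_j)$ differs from $\ip{\xi_i}{B^*B\xi_j}$ by at
most $C\ell^{2d+1}$. Bessel's inequality gives
$\sum_{ij}|\ip{\xi_i}{B^*B\xi_j}|^2\leq N\|B\|^4$. So by (\ref{Z}),
(\ref{lower}) and (\ref{ratio}),
\bea
\ell^{4d}\leq C\,Z(0)\leq\frac CN+C\,\ell^{4d+2}.
\eea
For small $\ell_1$ the last term is absorbed in the left-hand side, and
\bea
N\leq C\,\ell^{-4d}=C\,\ell_1^{-4d}\,(1+c)^{2d/(d_0-\eps)}.
\eea
By part (i) we have $1+c\leq Cc$, and $\eps$ was arbitrary. This proves part
(ii) of Theorem 1.

\subsection{Compactness and superselection sectors}

The eigenvalue $d_j$ is at most the $j$-th eigenvalue of $H$ in the
representation generated by the stress-energy tensor, which does not depend
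on the theory. By Theorem 2, each $f_{ijk}$ is then bounded independently of
the theory as well. A diagonal argument gives a subsequence along which all
these numbers converge. If the central charges are bounded, Theorem 1 bounds
the number of indices $j$ with $d_j\leq d$ uniformly along the sequence, so
the limiting dimensions tend to infinity with $j$. This proves Corollary 1.

For Corollary 2, decompose the Hilbert space of $\FF$ into its Bose and Fermi
parts $\HH_\pm$. The Bose subnet is a conformal net on $\HH_+$, so Theorem 1
bounds $\dim\Pi_d\HH_+$. The Bose subnet of the graded tensor product of
$\FF$ with itself is a conformal net on
$(\HH_+\otimes\HH_+)\oplus(\HH_-\otimes\HH_-)$. It has the stress-energy
tensor $T\otimes1+1\otimes T$ with central charge $2c$; indeed, (\ref{ward})
holds for product operators by the Leibniz rule and extends by weak
continuity in each of $a$ and $b$. Theorem 1 at energy $2d$ gives
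\bea
(\dim\Pi_d\HH_-)^2\leq C\,(2c)^{4d/d_0+2\eps}.
\eea
Since the sum in Corollary 2 equals $\dim\Pi_d\HH_++\dim\Pi_d\HH_-$, the
corollary follows.

\section{Concluding remarks}

In more than two dimensions the central charge does count degrees of freedom:
a single two-point function limits the number of fields of every spin below
any given dimension. Taking $d=D-1$ and $d=D$ in Theorem 1, one obtains
polynomial bounds on the number of conserved currents and on the number of
relevant and marginal couplings. At bounded central charge, a family of
theories can develop neither a continuous spectrum nor diverging OPE
coefficients. The decompactification limits familiar from two dimensions are
therefore absent.

The dimension of space-time entered the estimates through two counts of
mutually spacelike regions, one in Lemma 2 and one in Proposition 3. Each
produced the exponent $d_0$, which vanishes for $D=2$. The stress-energy
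tensor entered only through its two-point function and its Ward identity.
Its higher correlation functions are controlled by Proposition 1. It cannot
be dispensed with in Theorem 1, as a net generated by infinitely many
generalized free fields of the same dimension shows.

Three questions are left open. When $d$ is a multiple of $d_0$, the best
exponent of $c$ lies between $d/d_0$ and $2d/d_0$, by (\ref{free}) and
(\ref{main}). We expect the free field value, but have not proved it. We have
also not controlled the growth of the constant in (\ref{main}) with $d$, so
our result does not imply that $e^{-\beta H}$ is of trace class. Finally,
Corollary 1 concerns the numerical data of a theory, and we have not
reconstructed a net from their limits.

\appendix
\section{The energy flux from a small region}
\label{AA}\setcounter{equation}{0}

We prove (\ref{flux}). Let $r\leq1/16$, and let $a\in\cA(O_r)$ and
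$b\in\cA(O_{1/r}')$ be self-adjoint of norm one, with $\|a\|_1<\infty$. Put
\bea
F_\mu(x)=\ip{ab\,\Omega}{T^r_\mu(x)\Omega},\qquad
\Phi=\omega(\delta_P(a)\,b).
\eea
The vector field $F$ is smooth and conserved. By (\ref{smear}) and the
spectrum condition, it extends holomorphically to the forward tube and
continuously to its closure, where $|F_\mu|\leq C\sqrt c\,r^{-D}$. By (T1) and
locality, $F_\mu(x)$ is real at the real points with
\bea \label{realpts}
|\vec x|-|x^0|>2r,\qquad|\vec x|+|x^0|<1/r-r .
\eea
We first express $\Phi$ through the values of $F$ near the unit sphere at time
zero, and then through its values near the single point $x_*$.

Consider the charge of $F$ in a ball,
\bea
q=\rho^{D-1}\int_{|\vec y|<1}F^0(\tau,\rho\,\vec y\,)\,d^{D-1}y,
\qquad\tau=\frac u2\Bigl(s-\frac1s\Bigr),\quad
\rho=\frac u2\Bigl(s+\frac1s\Bigr),
\eea
as a function $q(s)$ at fixed $u\in[1,2]$. We have $\tau+\rho=us$ and
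$\tau-\rho=-u/s$, so all points of integration lie in the forward tube when
$\im s>0$. Hence $q$ is holomorphic in the upper half-plane and continuous up
to the real points $s\neq0$. At $s=i$ the radius $\rho$ vanishes, so $q(i)=0$.
At $s=1$ we have $q(1)=\ip{ab\,\Omega}{Q\Omega}$, where $Q$ is a local charge
to which (T2) applies with $O=O_r$ and $\tilde O=O_{1/r}$. Thus
\bea \label{Phi}
\Phi=2\,\im q(1)=2\,\im\int_i^1q'(s)\,ds,
\eea
the integral being taken along the unit circle. By the conservation law,
\bea \label{qprime}
q'(s)=\rho^{D-2}\int_{\Sph^{D-2}}
\Bigl(\frac{d\rho}{ds}\,F^0-\frac{d\tau}{ds}\,\vec n\cdot\vec F\Bigr)
(\tau,\rho\,\vec n)\,d\vec n .
\eea

For real $s$ with $4r\leq|s|\leq1/(4r)$, the points in (\ref{qprime}) satisfy
(\ref{realpts}), so $q'(s)$ is real. By the Schwarz reflection principle, $q'$
extends to the annulus $4r<|s|<1/(4r)$, and it is bounded there by $C\sqrt
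c\,r^{-2D}$. Consequently
\bea \label{laurent}
q'(s)=\sum_{j\in\ZZ}q_j\,s^j,\qquad q_j\in\RR,\qquad
|q_j|\leq C\sqrt c\;r^{-2D}\,(4r)^{|j|}.
\eea
Equation (\ref{Phi}) becomes $\Phi=\sum_jw_jq_j$, with
$w_j=2\,\im\int_i^1s^jds$ and $|w_j|\leq\pi$.

Let $I\subset(1,2)$ be a short interval close to $1$. Since the powers $s^j$
are linearly independent on $I$, there is a real $\chi\in C_c^\infty(I)$ with
$\int\chi(s)\,s^j\,ds=w_j$ for $|j|\leq m+2D$. By (\ref{laurent}),
$\int\chi(s)\,q'(s)\,ds$ differs from $\Phi$ by at most $C\sqrt c\,r^m$. Now
average over $u\in I$ with a smooth probability density. As $(u,s,\vec n)$ are
coordinates near the unit sphere at time zero, (\ref{qprime}) yields a real,
smooth, rotation invariant vector field $f_1$ with
\bea \label{shell}
\Bigl|\int f_1^\mu F_\mu\,d^Dx-\Phi\Bigr|\leq C\sqrt c\;r^m .
\eea
It is independent of $r$ and of the theory, and its support is as close to the
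sphere as we wish.

Multiplying $f_1$ by a suitably normalized bump function of the direction
$\vec n$, we write it as $f_1=\int_{K_0}Rf_2\,dR$, where $f_2$ is supported in
$O_{1/16}+x_*$ and $Rf_2$ is the rotated vector field. Put
\bea
\psi(R)=\int(Rf_2)^\mu F_\mu\,d^Dx=\ip{\alpha_R^{-1}(ab)\,\Omega}{\Psi},\qquad
\Psi=\int f_2^\mu(x)\,T^r_\mu(x)\Omega\,d^Dx .
\eea
Here $\Psi\in\cR(O_*)$ and $\|\Psi\|\leq C\sqrt c\,r^{-D}$. We claim that
$\psi$ is close to a fixed finite-dimensional space of functions on $K_0$.

Let $E=m+D$, and let $\chi_E$ be the function (\ref{types}) for the group
$K_0$. Decompose
\[
a=a_0+a_1,\qquad a_0=\int_{K_0}\chi_E(R)\,\alpha_R(a)\,dR,
\]
and likewise $b=b_0+b_1$. These four operators are self-adjoint, have norm at
most $C$, and are localized like $a$ and $b$, respectively. The vectors
$a_1\Omega$ and $Jb_1\Omega$ are of the form $V_r\zeta$ with
$\Pi_E\Delta^{1/4}\zeta=0$ and $\|\Delta^{1/4}\zeta\|\leq C$. The vectors
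$b\Psi$ and $Ja_0\Psi$ lie in $\cR(O_{1/2}')$, because $b$ and $a_0$ commute
with $\cA(O_*)$. Hence (\ref{cluster}) bounds both $\ip{a_1\Omega}{b\Psi}$ and
$\ip{b_1\Omega}{a_0\Psi}$ by $C\sqrt c\,r^m$. The same holds for the rotated
operators. Since $ab=a_0b_0+a_1b+a_0b_1$, we conclude that
\bea \label{band}
\bigl|\psi(R)-\ip{\alpha_R^{-1}(a_0)\,\alpha_R^{-1}(b_0)\,\Omega}{\Psi}\bigr|
\leq C\sqrt c\;r^m\qquad(R\in K_0).
\eea

The second term in (\ref{band}) is a real linear combination of real and
imaginary parts of products of two matrix elements of the representations
entering $\chi_E$. It thus belongs to a finite-dimensional space $\cV$ of real
analytic functions on $K_0$ that depends only on $D$ and $m$. As $K_0$ is
connected, no nonzero element of $\cV$ vanishes near the identity. So there is
a real smooth function $\chi_0$, supported in an arbitrarily small
neighborhood of the identity, such that integration against $\chi_0$ agrees on
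$\cV$ with the Haar integral. By (\ref{band}),
\bea
\Bigl|\int_{K_0}\chi_0(R)\,\psi(R)\,dR-\int_{K_0}\psi(R)\,dR\Bigr|
\leq C\sqrt c\;r^m .
\eea
The second integral equals $\int f_1^\mu F_\mu\,d^Dx$. In view of
(\ref{shell}), the vector field $f=\int_{K_0}\chi_0(R)\,Rf_2\,dR$ satisfies
(\ref{flux}). It is supported in $O_{1/8}+x_*$ if the support of $\chi_0$ is
small enough.

\end{document}
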